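# On the anomalous Fourier law for the kinetic Fermi–Pasta–Ulam–Tsingou chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear phonon Boltzmann equation of the FPUT-β chain on an interval of length $L$ whose ends emit phonons at temperatures $T_1$ and $T_2$. For arbitrary $T_1,T_2>0$ and all large $L$, we prove that it has a stationary solution whose energy per mode is bounded above and below uniformly in $L$. In every such solution the heat current is of exact order $(T_1-T_2)L^{-3/5}$, so the conductivity diverges as $L^{2/5}$. All modes of frequency much larger than $L^{-3/5}$ are in local equilibrium. Along subsequences, the temperature profile converges to a solution of a nonlinear and nonlocal substitute for Fourier's law.

## 1. Introduction

Hold the ends of a bar of length $L$ at temperatures $T_1$ and $T_2$. The stationary heat current $J$ defines the *conductivity* through

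$$J=\kappa(L)\,\frac{T_1-T_2}{L}.\tag{1.1}$$

Fourier's law requires $\kappa(L)$ to have a finite limit. In anharmonic chains that conserve momentum, it is believed to grow as a power of $L$ instead. The standard example is the FPUT-β chain, whose particles are joined by springs with a quadratic plus quartic potential. Simulations give exponents between about $1/3$ and $2/5$; see [10] for a review.

For weak anharmonicity one expects the chain to be described by Peierls' Boltzmann equation for phonons. Pereverzev [13] found that in this equation a phonon of small wave number $k$ collides at a rate $|k|^{5/3}$. This leads to the prediction

$$\kappa(L)\asymp L^{2/5}.\tag{1.2}$$

It is supported by simulations of the chain [2] and of the Boltzmann equation between two thermostats [3].

The rigorous evidence for (1.2) concerns systems without reservoirs, close to equilibrium. Lukkarinen and Spohn [9] proved that the current correlation of the linearized homogeneous equation decays as $t^{-3/5}$. This gives (1.2) if one cuts off the Green–Kubo integral at $t\sim L$. Mellet and Merino-Aceituno [11] derived a fractional heat equation, with generator $(-\Delta)^{4/5}$, from the linearized equation on the line. For the nonlinear equation, Germain, La and Menegaki [4] proved stability of the homogeneous equilibria with nonzero chemical potential. Menegaki and Xiang [12] treated a class of small inhomogeneous perturbations of these equilibria. Neither result covers the thermal equilibrium, whose phonon density is singular at $k=0$. The subject is surveyed in [5]. With reservoirs, an anomalous current has been computed for a harmonic chain with conservative noise [8], where the equations for the correlations are linear.

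To our knowledge, neither (1.2) nor the existence of a stationary state for large $L$ was known for the Boltzmann equation between reservoirs, even for small $T_1-T_2\neq0$. We prove both, for arbitrary temperatures. The result concerns the kinetic equation. We do not derive that equation from the chain, whose exponent at fixed anharmonicity may be different.

The method comes from the derivation of Fourier's law by Bricmont and Kupiainen [1], for a closure of the equations of a pinned three-dimensional crystal. Their linearized collision operator is a multiplication operator plus a compact one, with two zero modes, energy and phonon number. They write the state as a generalized Gibbs state with slowly varying temperature and chemical potential, plus a remainder. The remainder is controlled on the complement of the zero modes, and the two conservation laws determine the two profiles.

We use the same splitting. Here the collision rate vanishes at $k=0$, and the conservation laws become nonlocal. As in the linear theory of [11], the chemical potential tends to zero but still affects the limit. The number current, a by-product of the closure in [1], is what allows us to treat large temperature differences: it prevents energy from piling up in the long waves.

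The paper is organized as follows. Section 2 defines the model and Section 3 describes the argument informally. In Section 4 we derive the balance laws, and in Section 5 we state the Theorem. Sections 6 and 7 estimate the current and prove local equilibrium, assuming bounds on the energy per mode. In Section 8 we show that these bounds improve themselves as $L\to\infty$. Section 9 supplies the compactness and the linear theory needed for the continuation argument of Section 10. The collision kernel is estimated in the Appendix.

## 2. Phonon dynamics with boundary reservoirs

The wave number ranges over $I=(0,2\pi)$. The frequency and the velocity are

$$\omega(k)=\sin\frac k2,\qquad v(k)=\omega'(k)=\frac12\cos\frac k2 .$$

For a collision $(k_0,k_1)\to(k_2,k_3)$, write $f_i=f(k_i)$ and $\Delta f=f_0+f_1-f_2-f_3$. After absorbing the coupling constant in the unit of length, the stationary equation for the phonon density $W(x,k)$, $0\le x\le L$, is

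$$v\,\partial_xW(k_0)=\int\delta(\Delta\omega)\,\delta_{2\pi}(\Delta k)\prod_{i=0}^3(\omega_iW_i)\;\Delta\Big(\frac1W\Big)\,dk_1dk_2dk_3 .\tag{2.1}$$

Collisions that merely exchange the two phonons do not contribute. On the others, the delta functions times $dk_0\cdots dk_3$ define a finite measure $\mu$. It is invariant under the exchanges $0\leftrightarrow1$, $2\leftrightarrow3$ and $(0,1)\leftrightarrow(2,3)$. We use two facts from [9, Sections 2 and 3].

**(F1)** Let $F_\pm(k,k')=(\cos\frac k2+\cos\frac{k'}2)^2\pm4\sin\frac k2\sin\frac{k'}2$. The $(k_0,k_2)$ marginal of $\mu$ has density $2F_+^{-1/2}$. The $(k_0,k_1)$ marginal has density $4F_-^{-1/2}\mathbf 1(F_->0)$.

**(F2)** If $f\in L^1(I)$ and $\Delta f=0$ $\mu$-almost everywhere, then $f\in\mathrm{span}\{1,\omega\}$.

Let $V(k)dk$ be the common marginal of the $k_i$, and let $\mathrm E_k$ be the normalized $\mu$-average given $k_0=k$. Set

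$$Kf(k)=\mathrm E_k[f_1+f_2+f_3],\qquad Bf(k)=\mathrm E_k[f_2+f_3-f_1].$$

Statements about $k$ are meant almost everywhere, and suprema over $k$ are essential ones. Throughout, $p=9/4$.

**Lemma 2.1.**

(a) *$V\asymp\omega^{-1/3}$, and $\omega^{1/3}V\to c_0\in(0,\infty)$ as $\omega\to0$.*

(b) *$K|f|(k)\le C\omega(k)^{-4/27}\|f\|_{L^p(dk)}$.*

(c) *$K$ and $B$ are compact on $L^2(Vdk)$. If $f$ is orthogonal to $1$ and $\omega$ in this space, then $\int(\Delta f)^2d\mu\ge c\int f^2Vdk$.*

The asymptotics of $V$ and the statements about $B$ are due to [9]. The whole lemma is proved in the Appendix.

We work with the energy per mode $e=\omega W$, with $\varphi=\omega/e$, and with $y=x/L\in[0,1]$. Let $P=e_1e_2e_3$. Equation (2.1) becomes

$$\pm\partial_ye=\frac\lambda\omega\,\mathrm E_k[e_0P\,\Delta\varphi],\qquad\lambda(k)=\frac{L\omega^2V}{|v|},\tag{2.2}$$

where $\pm$ is the sign of $v$. Note that $e_0P\Delta\varphi$ is a cubic polynomial in $e_0,\dots,e_3$ with bounded coefficients. The reservoirs absorb the outgoing phonons and emit thermal ones:

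$$e(0,k)=T_1\quad(v>0),\qquad e(1,k)=T_2\quad(v<0).\tag{2.3}$$

Finally, we rescale the frequency:

$$\varepsilon=(2c_0L)^{-3/5},\qquad\xi=\omega/\varepsilon\in(0,1/\varepsilon).$$

By Lemma 2.1(a),

$$\lambda\asymp\xi^{5/3}/|v|,\qquad\lambda/\xi^{5/3}\to1\ \text{ as }\omega\to0 .\tag{2.4}$$

We write $f_\pm(\xi)$ for the values of $f$ at the two wave numbers with $\omega=\varepsilon\xi$ and $\pm v>0$. On each branch $|v|\,dk=\varepsilon\,d\xi$. We put $q=e_+-e_-$.

## 3. Heuristics

The collision term vanishes when $\varphi$ is a combination of $\omega$ and $1$. These are the generalized Gibbs states. We therefore write

$$\varphi=\beta(y)\,\omega+\varepsilon\gamma(y)+h(y,k),\qquad T=1/\beta.\tag{3.1}$$

A phonon collides about $\lambda$ times while crossing the interval. Modes with $\xi\gg1$ should thus be at the local temperature $T(y)$, and modes with $\xi\ll1$ should be ballistic. The current should be carried by $\xi\approx1$, and so be of order $\varepsilon$. This is the picture of [2].

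The typical collision partners of a mode with $\xi\approx1$ have frequency $\varepsilon^{1/3}$, so they are thermalized. Replacing $P$ by $T^3$ and dropping the remainders $h$ of the partners, we get

$$\pm\partial_ye_\pm=\xi^{5/3}T^3\Big[1-\Big(\beta+\frac\gamma\xi\Big)e_\pm\Big],\qquad e_+(0,\xi)=T_1,\quad e_-(1,\xi)=T_2 .\tag{3.2}$$

The profiles $\beta$ and $\gamma$ are constrained by conservation of energy and of phonon number:

$$\int_0^\infty q(y,\xi)\,d\xi=j,\qquad\int_0^\infty\big(q(y,\xi)-q(0,\xi)\big)\frac{d\xi}\xi=0 .\tag{3.3}$$

Here $j$ is the limit of $J/\varepsilon$. Equations (3.2) and (3.3) replace Fourier's law.

Two difficulties arise. First, $\gamma$ may be negative, in which case long waves are amplified, and we have no maximum principle. We assume $M^{-1}\le e\le M$, derive (3.2) and (3.3), and then prove that their solutions obey bounds *independent of $M$*. For large $L$, a solution therefore cannot reach the boundary of the set $M^{-1}\le e\le M$ as $T_2$ moves away from $T_1$.

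Second, a continuation argument needs compactness. The collisions of a given phonon form only a curve, and the cubic term need not smooth out oscillations in $k$. We shall use local equilibrium to show that the non-compact part of this term is small.

## 4. Current conservation

Let $e$ solve (2.2) and (2.3), and be bounded above and below by positive constants. By the symmetry of $\mu$, for bounded $f$,

$$\int\frac v\omega\,\partial_ye\,f\,dk=\frac L4\int e_0P\,\Delta\varphi\,\Delta f\,d\mu .\tag{4.1}$$

The integrals converge absolutely because $V$ is integrable.

### 4.1 Heat and number currents

Taking $f=\omega$ and $f=1$, we find that $J=\int ve\,dk$ is independent of $y$, and that

$$\int_0^{1/\varepsilon}q\,d\xi=j:=J/\varepsilon,\qquad\int_0^{1/\varepsilon}\big(q(y,\xi)-q(0,\xi)\big)\frac{d\xi}\xi=0 .\tag{4.2}$$

### 4.2 Entropy current

Let $H(t)=t-1-\log t$, and define

$$D=\frac L{4\varepsilon}\int_0^1\!\!\int e_0P(\Delta\varphi)^2d\mu\,dy,\qquad\mathcal H(\xi)=H\Big(\frac{e_+(1,\xi)}{T_2}\Big)+H\Big(\frac{e_-(0,\xi)}{T_1}\Big).$$

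With $f=\varphi$, (4.1) shows that $\int v\log e\,dk$ increases by $\varepsilon D$ from $y=0$ to $y=1$. At the two ends, insert $\log(e/T_i)=e/T_i-1-H(e/T_i)$, and use (2.3) and $\int v\,dk=0$. This gives the entropy balance

$$D+\int_0^{1/\varepsilon}\mathcal H\,d\xi=s:=j\Big(\frac1{T_2}-\frac1{T_1}\Big).\tag{4.3}$$

Put $G=\mathrm E_kP$. By (2.2) and the Cauchy–Schwarz inequality, $(\partial_ye)^2\le(\lambda/\omega)^2eG\,\mathrm E_k[e_0P(\Delta\varphi)^2]$. Hence

$$\sum_\pm\int_0^{1/\varepsilon}\!\!\int_0^1\frac{(\partial_y\sqrt{e_\pm})^2}{\lambda G_\pm}\,dy\,d\xi\le D .\tag{4.4}$$

## 5. The space of stationary states

Let $X$ be the Banach space of $e\in L^\infty([0,1]\times I)$ with $v\partial_ye\in L^\infty$. An *$M$-bounded state* is a solution $e\in X$ of (2.2) and (2.3) with $M^{-1}\le e\le M$.

A *limit state* consists of a positive continuous function $T=1/\beta$, a function $\gamma\in L^2(0,1)$ and a number $j$, such that the solutions $e_\pm$ of (3.2) have the following properties:

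- they are bounded above and below by positive constants, and $e_\pm\to T$ uniformly as $\xi\to\infty$;
- $q\in L^1(dy\,d\xi)$, and (3.3) holds with absolutely convergent integrals, the first identity for almost every $y$ and the second for every $y$;
- they satisfy the entropy inequality

$$\sum_\pm\int_0^\infty\!\!\int_0^1\frac{(\partial_y\sqrt{e_\pm})^2}{\xi^{5/3}T^3}\,dy\,d\xi+\int_0^\infty\mathcal H\,d\xi\le j\Big(\frac1{T_2}-\frac1{T_1}\Big).\tag{5.1}$$

**Theorem.** *For every $\Theta\ge1$ there is $M_*$, and for every $M\ge M_*$ there are $L_0$ and $C$, such that the following holds for $T_1,T_2\in[\Theta^{-1},\Theta]$ and $L\ge L_0$.*

(a) *There exists an $M_*$-bounded state, and every $M$-bounded state is $M_*$-bounded.*

(b) *In every such state, $J$ has the sign of $T_1-T_2$, and*

$$C^{-1}|T_1-T_2|\,L^{-3/5}\le|J|\le C\,|T_1-T_2|\,L^{-3/5}.$$

*Thus $C^{-1}L^{2/5}\le\kappa(L)\le CL^{2/5}$ whenever $T_1\ne T_2$.*

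(c) *Every such state has a temperature profile $T$, with $\|T\|_{C^{3/10}}\le C$, $T(0)=T_1$ and $|T(1)-T_2|\le CL^{-3/10}$, for which*

$$|e(y,k)-T(y)|\le C\big(L^{3/5}\omega(k)\big)^{-\alpha},\qquad\alpha=4/243 .$$

(d) *Every sequence of such states with $L\to\infty$ has a subsequence that converges to a limit state: $J/\varepsilon$ converges, $T$ converges uniformly, and $e_\pm$ converges uniformly on $[0,1]\times(0,1/\varepsilon)$.*

**Remarks.** 1. We do not prove uniqueness, for finite $L$ or for the limit states, and so we do not assert that $L^{-2/5}\kappa(L)$ converges. Parts (b)–(d) apply to every family of solutions that stays bounded above and below. They say nothing about possible degenerate families.

2. In the proofs, $A\lesssim A'$ means $A\le CA'$ with $C$ depending only on $M$, except in Section 8.2. We always take $L$ large depending on $M$, and $o(1)$ refers to $L\to\infty$, uniformly over $M$-bounded states. The norm of $L^r(0,1)$ is $\|\cdot\|_r$, and that of $L^2(dy\,Vdk)$ is $\|\cdot\|$. We shall often use

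$$\|f\|_\infty^2\le2\|f\|_2\|f'\|_2\qquad\text{if }f(0)=0.\tag{5.2}$$

## 6. The size of the current

Let $e$ be an $M$-bounded state. For each $y$, project $\varphi$ orthogonally onto the zero modes in $L^2(Vdk)$:

$$\varphi=\beta^\circ\omega+\varepsilon\gamma+h^\circ,\qquad\text{that is,}\qquad\frac1e=\beta^\circ+\frac\gamma\xi+\frac{h^\circ}{\varepsilon\xi}.\tag{6.1}$$

Since $\varphi$ is bounded, $|\beta^\circ|+\varepsilon|\gamma|+|h^\circ|\lesssim1$. Lemma 2.1(c) and (4.3) give $\|h^\circ\|^2\lesssim s\varepsilon/L\asymp s\varepsilon^{8/3}$. From this, and from (4.4) and (2.4),

$$\int_0^{1/\varepsilon}\xi^{-1/3}\|h^\circ_\pm/\varepsilon\|_2^2\,d\xi\lesssim s,\qquad\int_0^{1/(2\varepsilon)}\xi^{-5/3}\|\partial_ye_\pm\|_2^2\,d\xi\lesssim s .\tag{6.2}$$

Both zero modes are even in the velocity, so (6.1) implies $|q|\lesssim|h_+^\circ-h^\circ_-|/(\varepsilon\xi)$. By the Cauchy–Schwarz inequality, for $R\ge1$,

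$$\int_R^{1/\varepsilon}\|q\|_1\,d\xi\lesssim s^{1/2}R^{-1/3},\qquad\int_0^{1/R}\|\partial_ye_\pm\|_1\frac{d\xi}\xi\lesssim s^{1/2}R^{-1/3}.\tag{6.3}$$

**Proposition 6.1.** *Let $\delta=|T_1-T_2|$. Then $j$ has the sign of $T_1-T_2$, $|j|\asymp\delta$ and $s\asymp\delta^2$. If $\delta=0$, then $e\equiv T_1$.*

**Proof.** By (4.3), $s\ge0$ and $s\asymp\delta|j|$. For $\xi<1$ we have $|q|\le\delta+\|\partial_ye_+\|_1+\|\partial_ye_-\|_1$. Integrate the first identity in (4.2) over $y$, and use (6.3) with $R=1$. This gives $|j|\lesssim\delta+s^{1/2}$, and hence $|j|\lesssim\delta$.

Conversely, $\delta\le\|\partial_ye_+\|_1+|e_+(1,\xi)-T_2|$, and the last term is $\lesssim\mathcal H^{1/2}$. Integrating over $\xi<1$ gives $\delta\lesssim s^{1/2}$, and hence $\delta\lesssim|j|$. The sign of $j$ follows from $s\ge0$. If $\delta=0$, then $D=0$, and $\partial_ye=0$ by (4.4). ∎

From now on we use only $s\lesssim1$.

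## 7. Local equilibrium

### 7.1 The two profiles

**Proposition 7.1.** *Every $M$-bounded state has a decomposition (3.1) such that:*

(a) *$\|\beta\|_{C^{3/10}}\lesssim1$, $(2M)^{-1}\le\beta\le2M$, $\beta(0)=1/T_1$ and $|\beta(1)-1/T_2|\lesssim\varepsilon^{1/2}$;*

(b) *$\gamma$ lies in a compact subset of $L^2(0,1)$ that depends only on $M$;*

(c) *$|h|\lesssim1$ and $\|h\|\lesssim\varepsilon^{4/3}$.*

**Proof.** Fix bounded functions $a,b$ on $[1,2]$ with

$$\int a\,dt=\int\frac bt\,dt=1,\qquad\int\frac at\,dt=\int b\,dt=0 .$$

For $1\le R\le R_*:=1/(4\varepsilon)$, measure the profiles on the modes $\xi\approx R$:

$$\beta_R(y)=\int_1^2\frac{a(t)\,dt}{e_+(y,Rt)},\qquad\gamma_R(y)=R\int_1^2\frac{b(t)\,dt}{e_+(y,Rt)} .$$

By (6.1), (6.2) and the Cauchy–Schwarz inequality,

$$\|\beta_R-\beta^\circ\|_2\lesssim R^{-4/3},\quad\|\beta_R'\|_2\lesssim R^{1/3},\quad\|\gamma_R-\gamma\|_2\lesssim R^{-1/3},\quad\|\gamma_R\|_{H^1}\lesssim R^{4/3}.\tag{7.1}$$

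Set $\beta=\beta_{R_*}$, replace $\gamma$ by $\gamma_{R_*}$, and absorb the differences in $h$. By (7.1), the change in $h$ is bounded and has norm $\lesssim\varepsilon^{4/3}$. This proves (c).

For *every* $R\ge1$, the new $\gamma$ lies within $CR^{-1/3}$, in $L^2$, of the ball of radius $CR^{4/3}$ in $H^1$. For $R>R_*$ it lies in that ball. These balls are compact in $L^2$, so (b) follows.

Every $\beta_R$ equals $1/T_1$ at $y=0$. By (5.2) and (7.1), $\|\beta_R-\beta_{R'}\|_\infty\lesssim R^{-1/2}$ for $R\le R'\le2R$. Summing over dyadic scales gives $\|\beta-\beta_R\|_\infty\lesssim R^{-1/2}$. Therefore

$$|\beta(y)-\beta(y')|\lesssim R^{-1/2}+R^{1/3}|y-y'|^{1/2},$$

and the first term is absent for $R=R_*$. The choice $R=\min(R_*,|y-y'|^{-3/5})$ gives the Hölder bound.

The bound at $y=1$ follows from $\int\mathcal H\,d\xi\lesssim1$ and the Cauchy–Schwarz inequality. Finally, the average of $1/e$ over $\{\frac14\le\omega\le\frac12\}$ lies in $[M^{-1},M]$ and differs from $\beta$ by $O(\varepsilon)$ in $L^2(0,1)$. With the Hölder bound, this gives $(2M)^{-1}\le\beta\le2M$ for large $L$. ∎

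### 7.2 Nonlinear terms

Insert (3.1) into (2.2) for the three partners, and use $\Delta\omega=0$. The result is the exact version of (3.2):

$$\pm\partial_ye=\lambda G\Big[1-\Big(\beta+\frac\gamma\xi+\frac r\omega\Big)e\Big],\qquad r=\frac{\mathrm E_k[P(h_2+h_3-h_1)]}G,\qquad|r|\lesssim K|h| .\tag{7.2}$$

Let $c_1=1/(4M^4)$, and let $y_0\in\{0,1\}$ be the end at which the mode $k$ enters. If $\pm\partial_yu=\lambda(-au+F)$ with $a\ge c_1$, then

$$|u(y)|\le|u(y_0)|\exp(-c_1\lambda|y-y_0|)+\lambda\int_0^1\exp(-c_1\lambda|y-z|)\,|F(z)|\,dz .\tag{7.3}$$

Denote by $[F](k)$ the supremum over $y$ of the last term. Hölder's inequality gives $[F]\lesssim\min(\lambda,\lambda^{1/m})\|F\|_m$ for $1\le m\le\infty$. In particular,

$$[\gamma/\xi]\lesssim|v|^{-1/2}\min(\xi^{2/3},\xi^{-1/6}).\tag{7.4}$$

**Lemma 7.2.**

(a) *If $|g|\le A$ and $\|g\|\le A\varepsilon^{4/3}$, then $[\,\omega^{-1}K|g|\,]\lesssim A\varepsilon^{1/27}|v|^{-1/2}$.*

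(b) *If $f$ is bounded on $I$ and $\omega(k)\ge\varepsilon^{5/4}$, then*

$$K|f|(k)\lesssim\sup_{\omega\ge\varepsilon^{1/2}}|f|+\varepsilon^{1/27}\sup|f| .$$

**Proof.** (a) Since $V\gtrsim1$, interpolation gives $\|g\|_{L^p(dy\,dk)}\lesssim A\varepsilon^{32/27}$. By Lemma 2.1(b),

$$\|\omega^{-1}K|g|(\cdot,k)\|_p\lesssim A\varepsilon^{1/27}\xi^{-31/27}.$$

Multiply by $\min(\lambda,\lambda^{4/9})\lesssim|v|^{-1/2}\min(\xi^{45/27},\xi^{20/27})$.

(b) Apply Lemma 2.1(b) to $f\,\mathbf 1(\omega<\varepsilon^{1/2})$. Its contribution is $\lesssim\varepsilon^{-5/27}\varepsilon^{6/27}\sup|f|$. ∎

**Proposition 7.3.** *With $T=1/\beta$ and $\alpha=4/243$,*

$$|e-T|\lesssim\xi^{-\alpha},\qquad\text{and}\qquad K|e-T|\lesssim\varepsilon^{\alpha/2}\ \text{ for }\omega\ge\varepsilon^{5/4}.\tag{7.5}$$

**Proof.** Fix $y$ and let $u(z)=e(z,k)-T(y)$. By (7.2),

$$\pm u'=\lambda\Big(-G\beta u+G\beta\,\big(T(z)-T(y)\big)-Ge\Big(\frac\gamma\xi+\frac r\omega\Big)\Big).$$

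Use (7.3), (7.4), Proposition 7.1 and Lemma 7.2(a). For $1\le\xi\le1/\varepsilon$ we obtain

$$|e-T|\lesssim\lambda^{-3/10}+\varepsilon^{1/2}+|v|^{-1/2}(\xi^{-1/6}+\varepsilon^{1/27})\lesssim|v|^{-1/2}\xi^{-1/27}.\tag{7.6}$$

For $\xi\le1$ we simply have $|e-T|\lesssim1$. This proves the first claim for $\omega\le\frac12$.

It remains to treat the slow phonons near $k=\pi$. Since $|e-T|^p\lesssim|e-T|$, integrating (7.6) gives $\|e(y,\cdot)-T(y)\|_{L^p(dk)}\lesssim\varepsilon^\alpha$ for every $y$. For $\omega\ge\frac12$, Lemma 2.1(b) then gives $K|e-T|\lesssim\varepsilon^\alpha$, and (2.2) reads

$$\pm\partial_ye=\lambda\big(T^2(T-e)+O(\varepsilon^\alpha)\big).$$

Applying (7.3) as above gives $|e-T|\lesssim\varepsilon^\alpha\le\xi^{-\alpha}$.

The second claim follows from the first and Lemma 7.2(b). ∎

## 8. The conservation laws in the limit

### 8.1 Convergence

**Proposition 8.1.** *Every sequence of $M$-bounded states with $L\to\infty$, with possibly varying boundary temperatures, has a subsequence that converges to a limit state as in part (d) of the Theorem.*

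**Proof.** By Propositions 6.1 and 7.1, we may assume that $T_1$, $T_2$ and $j$ converge, that $\beta$ converges uniformly, and that $\gamma$ converges in $L^2$. Let $\bar e_\pm$ solve (3.2) with the limiting data.

View (7.2) and (3.2) as linear differential equations in $y$, and fix $R$. For $\varepsilon^{1/4}\le\xi\le R$, we have $G-T^3\to0$ by (7.5), and $\lambda/\xi^{5/3}\to1$, both uniformly. For all $\xi\le R$, $\|\lambda r/\omega\|_1\to0$ uniformly by Lemma 7.2(a). For $\xi\le\varepsilon^{1/4}$, the remaining coefficients of both equations are $O(\varepsilon^{1/6})$ in $L^1(0,1)$.

So the differences of the coefficients tend to zero in $L^1(0,1)$, uniformly in $\xi\le R$. By Gronwall's inequality, $e_\pm\to\bar e_\pm$ uniformly for $\xi\le R$. By the equations, $\partial_ye_\pm\to\partial_y\bar e_\pm$ in $L^1([0,1]\times(0,R))$.

The bounds $M^{-1}\le e\le M$ and $|e-T|\lesssim\xi^{-\alpha}$ pass to the limit. The latter makes the convergence uniform for all $\xi<1/\varepsilon$. The tails of the integrals in (4.2) are uniformly small, by (6.3) and $|q|\lesssim\xi^{-\alpha}$. This gives $q\in L^1$ and (3.3) in the limit. Finally, (5.1) follows from (4.3), (4.4) and Fatou's lemma, along a further subsequence. ∎

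### 8.2 Bounds independent of $M$

In this subsection, all constants depend only on $\Theta$.

**Proposition 8.2.** *There is $M_0=M_0(\Theta)$ such that every limit state with $T_1,T_2\in[\Theta^{-1},\Theta]$ satisfies $M_0^{-1}\le e_\pm\le M_0$.*

**Proof.** Reflecting the interval if necessary, we assume $j\ge0$. Let $\ell=\int_0^1T^3dy$. Use the coordinate $\tau=\ell^{-1}\int_0^yT^3$, and multiply $\xi$, $\gamma$ and $j$ by $\ell^{3/5}$. This preserves (3.3) and the range of $e_\pm$. Equations (3.2) and (5.1) give

$$\pm\partial_\tau e_\pm=\xi^{5/3}\Big[1-\Big(\beta+\frac\gamma\xi\Big)e_\pm\Big],\tag{8.1}$$

$$\int_0^\infty(d^2+\mathcal H)\,d\xi\le\Theta j,\qquad d(\xi)^2:=\xi^{-5/3}\sum_\pm\|\partial_\tau\sqrt{e_\pm}\|_2^2 .\tag{8.2}$$

By the boundary conditions,

$$|\sqrt{e_+}-\sqrt{T_1}|\le\xi^{5/6}d,\qquad|\sqrt{e_-}-\sqrt{T_2}|\le\xi^{5/6}d .\tag{8.3}$$

*Step 1: $j\lesssim1$.* Define $\eta<1$ by $4\Theta\eta^{5/3}=1$. We may suppose that $j\ge2$ and $j^{-3/2}\le\eta$. Conservation of phonon number says that

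$$\int_0^\infty N\,\frac{d\xi}\xi=0,\qquad N(\xi)=e_+(1,\xi)+e_-(0,\xi)-T_1-T_2 .$$

By (8.3), $|N|\lesssim\xi^{5/6}d+\xi^{5/3}d^2$. Also $|N|\lesssim\mathcal H+\mathcal H^{1/2}$, because $|t-1|\lesssim H(t)+H(t)^{1/2}$. Use the first bound for $\xi<j^{-3/2}$ and the second for $\xi>j$. By (8.2) and the Cauchy–Schwarz inequality, each of these ranges contributes $O(1)$ to $\int|N|\,d\xi/\xi$. Since $e_+>0$, it follows that

$$\int_{j^{-3/2}}^{j}e_-(0,\xi)\,\frac{d\xi}\xi\lesssim\log j .\tag{8.4}$$

Next, the unknown profiles cancel from the derivative of the product $e_+e_-$, as in the quadratic integrals of radiative transfer [14]. Indeed, (8.1) gives $\partial_\tau(e_+e_-)=-\xi^{5/3}q$. Hence

$$\int_0^1q\,d\tau=\xi^{-5/3}\big(T_1e_-(0,\xi)-T_2e_+(1,\xi)\big)\le\Theta\,\xi^{-5/3}e_-(0,\xi).\tag{8.5}$$

Now split $j=\int_0^\infty\!\int_0^1q\,d\tau\,d\xi$ into three ranges.

- For $\xi<\eta$, (8.3) gives $q\le2\Theta+2\xi^{5/3}d^2$. The contribution is at most $2\Theta+j/2$.
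- For $\eta<\xi<j$, the contribution is $\lesssim\log j$, by (8.5) and (8.4).
- For $\xi>j$, it is $\lesssim1$, by (8.5), (8.2) and $e_-(0,\xi)\lesssim1+\mathcal H$.

Thus $j\lesssim1+\log j$, and so $j\lesssim1$.

*Step 2: $\|\beta\|_2+\|\gamma\|_2\lesssim1$.* We now know that $\int d^2\,d\xi\lesssim1$. So every interval $[R,2R]$ contains a point $\xi$, which we call *good*, such that

$$\|\partial_\tau\sqrt{e_+}(\cdot,\xi)\|_2\lesssim R^{1/3}.\tag{8.6}$$

Equation (8.1) can be written as

$$\frac1{e_+}=\beta+\frac\gamma\xi+2\xi^{-5/3}\,\frac{\partial_\tau\sqrt{e_+}}{\sqrt{e_+}} .\tag{8.7}$$

Choose good points in $[R,2R]$ and $[4R,8R]$, with $R=R(\Theta)$ so small that (8.6) forces $e_+\asymp1$ at both. By (8.7), $\beta+\gamma/\xi$ is bounded in $L^2$ at two separated values of $\xi$. This proves the claim.

*Step 3: $T\asymp1$.* For $n\ge0$, choose a good point $\xi_n\in[R,2R]$ with $R=2^n$. Put $f_n=\sqrt{e_+}(\cdot,\xi_n)$ and $w_n=f_n^{-2}$. By (8.6), (8.7) and Step 2,

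$$w_{n+1}-w_n=g_n+\frac{\rho_{n+1}}{f_{n+1}}-\frac{\rho_n}{f_n},\qquad\|g_n\|_2\lesssim R^{-1},\quad\|\rho_n\|_2\lesssim R^{-4/3}.\tag{8.8}$$

Let $W=\max(\|w_n\|_\infty,\|w_{n+1}\|_\infty)$, so that $W\ge\Theta^{-1}$. Then

$$\|w_{n+1}-w_n\|_2\lesssim R^{-1}W^{1/2},\qquad\|w_n'\|_2+\|w_{n+1}'\|_2\lesssim R^{1/3}W^{3/2}.$$

By (5.2),

$$\|w_{n+1}-w_n\|_\infty\lesssim R^{-1/3}W .\tag{8.9}$$

Similarly, let $S=\max(\|f_n\|_\infty,\|f_{n+1}\|_\infty)$. By (8.6), $S\lesssim R^{1/3}$. Multiplying (8.8) by $f_n^2f_{n+1}^2/(f_n+f_{n+1})$ gives

$$\|f_{n+1}-f_n\|_2\lesssim S^3R^{-1}+S^2R^{-4/3}\lesssim S^2R^{-2/3}.$$

By (5.2) and (8.6),

$$\|f_{n+1}-f_n\|_\infty\lesssim R^{-1/6}S .\tag{8.10}$$

By (8.9) and (8.10), from some index $n_0(\Theta)$ on, the norms $\|w_n\|_\infty$ and $\|f_n\|_\infty$ grow at each step by at most a factor $(1-C2^{-n/6})^{-1}$. The product of these factors converges.

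At $n_0$, $f_{n_0}\lesssim1$ by (8.6). Also, by (8.1) and Step 2,

$$w_{n_0}\le\Theta\exp\big(\xi_{n_0}^{5/3}\|\beta+\gamma/\xi_{n_0}\|_1\big)\lesssim1 .$$

Since $f_n^2\to T$ and $w_n\to1/T$, we conclude that $T\asymp1$.

*Step 4: $e_\pm\asymp1$.* Solving (8.1),

$$e_+(\tau,\xi)=T_1\mathcal E(0,\tau)+\xi^{5/3}\int_0^\tau\mathcal E(z,\tau)\,dz,\qquad\mathcal E(z,\tau)=\exp\Big(-\int_z^\tau(\xi^{5/3}\beta+\xi^{2/3}\gamma)\Big).$$

Let $t=\xi^{5/3}(\tau-z)$. By Step 2,

$$\xi^{2/3}\Big|\int_z^\tau\gamma\Big|\lesssim\xi^{2/3}(\tau-z)^{1/2}\le t^{2/5}.$$

With Step 3, this gives $c\exp(-Ct)\le\mathcal E\le C\exp(-ct)$. Hence $e_+\asymp1$. The same argument applies to $e_-$. ∎

We take $M_0\ge\Theta$ and set $M_*=2M_0$.

**Corollary 8.3.** *Given $M$, if $L$ is large enough and $T_1,T_2\in[\Theta^{-1},\Theta]$, then every $M$-bounded state is $M_*$-bounded.*

**Proof.** A sequence of counterexamples with $L\to\infty$ would have a subsequence converging uniformly to a limit state. The values of that state lie in $[M_0^{-1},M_0]$, a contradiction. ∎

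## 9. Compactness and the linear problem

In this section $L\ge L_0(M)$ is fixed, and $C_L$ denotes constants that may depend on it.

**Proposition 9.1.** *For fixed $T_1$, the set of all $M$-bounded states, with $T_2$ free, is compact in $X$.*

**Proof.** Let $e,\tilde e$ be two such states. Put

$$u=\log(e/\tilde e),\qquad U(k)=\sup_y|u(y,k)|,\qquad A=\sup_kU,\qquad g=\varphi-\tilde\varphi .$$

Then $g=-\omega bu$ with $M^{-1}\le b\le M$. We claim that

$$A\le C_L\zeta,\qquad\zeta:=\varepsilon^{-4/3}\big(|T_2-\tilde T_2|+\|Bg\|\big).\tag{9.1}$$

The claim implies the proposition. Indeed, $|\varphi|\le M$ and $|\partial_y\varphi|\le C_L/|v|$, so the maps $y\mapsto\varphi(y,\cdot)\in L^2(Vdk)$ are bounded and equicontinuous. Since $B$ is compact, the Arzelà–Ascoli theorem shows that any sequence of states has a subsequence along which $B\varphi$ and $T_2$ converge. By (9.1) this subsequence is Cauchy in $L^\infty$, and by (2.2) it is Cauchy in $X$. Its limit is an $M$-bounded state.

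To prove (9.1), divide (2.2) by $e$ and subtract the same equation for $\tilde e$. Since $\Delta\tilde\varphi=\Delta\tilde h$,

$$\pm\partial_yu=\lambda\Big(-Gbu+\frac S\omega\Big),\qquad S=-\mathrm E_k[P(g_2+g_3-g_1)]+\mathrm E_k[(P-\tilde P)\Delta\tilde h].\tag{9.2}$$

*The $L^2$ bound.* By (7.3) and Young's inequality, $\|g\|\lesssim|T_2-\tilde T_2|+\|S\|$. The second term of $S$ has norm $\lesssim A\varepsilon^{4/3}$. The first term is $-T^3Bg$ plus an error.

For $\omega\ge\varepsilon^{5/4}$, the error is $\lesssim(K|e-T|)^{1/2}(Kg^2)^{1/2}$. By (7.5), this has norm $\lesssim\varepsilon^{\alpha/4}\|g\|$. For $\omega<\varepsilon^{5/4}$, the error is $\lesssim K|g|$. The operator $\mathbf 1(\omega<\varepsilon^{5/4})K$ has norm $o(1)$, because $K$ is compact. Absorbing the errors, we get

$$\|g\|\lesssim(A+\zeta)\varepsilon^{4/3}.\tag{9.3}$$

*The pointwise bound.* We have

$$|S|\lesssim K|g|+A\,K|\tilde h|+|\tilde h|\,KU .$$

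Lemma 7.2(a) applies to the first term by (9.3), and to the second by Proposition 7.1(c). For the third, write $\tilde h/\omega=1/\tilde e-\tilde\beta-\tilde\gamma/\xi$, and use (7.4) and (7.5). Then (7.3) gives

$$U\lesssim\zeta+|v|^{-1/2}\Big(\varepsilon^{1/27}(A+\zeta)+\min(\xi^{2/3},\xi^{-\alpha})\,KU\Big).\tag{9.4}$$

Call a quantity *negligible* if it is at most $o(1)A+C_L\zeta$. We show that $U$ is negligible on successive ranges of $k$.

First, $KU\le3A$, so (9.4) gives

$$U\lesssim|v|^{-1/2}(\zeta+\varepsilon^{\alpha/2}A)\qquad\text{if }\omega\le\varepsilon^{5/4}\text{ or }\omega\ge\varepsilon^{1/2}.$$

Hence $U$ is negligible in these two ranges, provided $|v|\ge\varepsilon^{\alpha/2}$. The remaining $k$ form a set of measure $o(1)$, so $\|U\|_{L^p(dk)}$ is negligible.

Second, for $\omega\ge\frac12$ use $|S|\lesssim KU\lesssim\|U\|_{L^p(dk)}$ in (9.2) and (7.3). It follows that $U$ is negligible on all of $\{\omega\ge\varepsilon^{1/2}\}$.

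Third, by Lemma 7.2(b), $KU$ is now negligible for $\varepsilon^{5/4}\le\omega\le\varepsilon^{1/2}$. By (9.4), so is $U$.

Therefore $A\le o(1)A+C_L\zeta$, which proves (9.1). ∎

Write the boundary value problem as $\mathcal F(e)=0$, where

$$\mathcal F(e)=\Big(v\partial_ye-L\omega V\,\mathrm E_k[e_0P\Delta\varphi],\ \ e_{\rm in}-T_{\rm in}\Big)\in Y:=L^\infty([0,1]\times I)\times L^\infty(I).$$

Here $e_{\rm in}(k)=e(y_0,k)$, and $T_{\rm in}$ is the value prescribed in (2.3). The map $\mathcal F:X\to Y$ is a continuous polynomial, hence smooth.

**Proposition 9.2.** *At every $M$-bounded state, $D\mathcal F$ is Fredholm of index zero. At a constant state it is invertible.*

**Proof.** We have $D\mathcal F\,f=(v\partial_yf+af-\mathcal Kf,\ f_{\rm in})$, where

$$a=L\omega V\,\mathrm E_k[P(\varphi_2+\varphi_3-\varphi_1)],\qquad|\mathcal Kf|\le C_L\,\omega V\,K|f|\le C_L\|f(y,\cdot)\|_{L^p(dk)} .$$

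The function $a$ is bounded. For $\omega\ge\frac12$ it equals $L\omega^2V(T^2+o(1))$ by (7.5), so there it is bounded below by a positive constant. Hence $f\mapsto(v\partial_yf+af,f_{\rm in})$ is an isomorphism from $X$ onto $Y$. Let $\mathcal S$ be its inverse on data with zero inflow. By Hölder's inequality,

$$\|\mathcal SF(\cdot,k)\|_\infty\le C_L|v|^{-1/m}\|F(\cdot,k)\|_m,\qquad1\le m\le\infty .$$

It follows that $|\mathcal{SK}f|\le C_L|v|^{-1/3}\|f\|_{L^3(dy\,dk)}$. Since $|v|^{-1/3}\in L^p(dk)$, the operator $(\mathcal{SK})^2$ is bounded from $L^3$ to $L^\infty$. It is therefore weakly compact on $L^\infty$. By the Dunford–Pettis property, a product of two weakly compact operators on $L^\infty$ is compact, so $(\mathcal{SK})^4$ is compact there.

As $\mathcal{SK}$ maps $L^\infty$ boundedly into $X$, the operator $(\mathcal{SK})^5$ is compact on $X$. Hence $1-\mathcal{SK}$ is Fredholm of index zero on $X$, and so is $D\mathcal F$.

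At $e\equiv T_1$, an element of the kernel satisfies $f_{\rm in}=0$ and

$$v\partial_yf=-LT_1^2\,\omega V\,\mathrm E_k[\Delta(\omega f)].$$

Multiply by $f$ and integrate. With $f_{\rm out}(k)=f(1-y_0,k)$, this gives

$$\frac12\int|v|f_{\rm out}^2\,dk+\frac{LT_1^2}4\int_0^1\!\!\int\big(\Delta(\omega f)\big)^2d\mu\,dy=0 .$$

Thus $\Delta(\omega f)=0$, so $\partial_yf=0$ and $f=0$. ∎

## 10. Proof of the Theorem

Part (b) is Proposition 6.1. Part (c) follows from Propositions 7.1 and 7.3, and part (d) is Proposition 8.1. The second assertion of (a) is Corollary 8.3.

It remains to prove existence. We use the mod 2 degree argument for Fredholm maps [15], in a form that we spell out. Take $L$ so large that Corollary 8.3 and Section 9 apply with $M=2M_*$. Let $\mathcal F(e,t)$ be the map above, with right-hand temperature $T_1+t(T_2-T_1)$. Let

$$Z=\{(e,t):\ 0\le t\le1,\ \mathcal F(e,t)=0,\ M_*^{-1}\le e\le M_*\}.$$

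This set has three properties.

- It is compact, by Proposition 9.1.
- Every zero of $\mathcal F$ near $Z$ with $0\le t\le1$ is $2M_*$-bounded, and so belongs to $Z$ by Corollary 8.3.
- At $t=0$ it consists of the single point $e\equiv T_1$, by Proposition 6.1. There $D_e\mathcal F$ is invertible.

Suppose that $Z$ does not meet $\{t=1\}$. By compactness and Proposition 9.2, there are a finite-dimensional subspace $Y_0\subset Y$ and a neighbourhood $\mathcal U\subset\{t<1\}$ of $Z$ on which $D_e\mathcal F$ is Fredholm of index zero and $\mathrm{Ran}\,D_e\mathcal F+Y_0=Y$. By the implicit function theorem,

$$\mathcal N=\mathcal F^{-1}(Y_0)\cap\mathcal U\cap\{t\ge0\}$$

is a smooth manifold of dimension $\dim Y_0+1$, with boundary $\mathcal N\cap\{t=0\}$.

Choose a compact neighbourhood $\mathcal N'$ of $Z$ in $\mathcal N$ that contains no other zero of $\mathcal F$. For small $z\in Y_0$, the set $\mathcal F^{-1}(z)\cap\mathcal N'$ is compact and close to $Z$, so it lies in the interior of $\mathcal N'$ relative to $\mathcal N$. By Sard's theorem we can choose such a $z$ that is a regular value both there and on the boundary $t=0$.

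Then $\mathcal F^{-1}(z)\cap\mathcal N'$ is a compact one-dimensional manifold, whose boundary consists of its points with $t=0$. By the inverse function theorem at $e\equiv T_1$, there is exactly one such point. But a compact one-dimensional manifold has an even number of boundary points. Hence $Z$ meets $\{t=1\}$, and an $M_*$-bounded state exists. ∎

## Appendix. The collision kernel

**Proof of Lemma 2.1.** By the symmetry $k\to2\pi-k$, we may assume $\theta=k/2\le\pi/2$. Write the wave number of the partner as $2\pi-2z$, with $0<z<\pi$. Then

$$F_\pm=(\cos\theta-\cos z)^2\pm4\sin\theta\sin z .$$

We first check that

$$F_+\gtrsim z^4+\theta z .\tag{A.1}$$

If $z\le3\theta/2$, then $\sin\theta\sin z\gtrsim\theta z\gtrsim z^4$. If $z>3\theta/2$, then

$$\cos\theta-\cos z=2\sin\frac{z+\theta}2\sin\frac{z-\theta}2\gtrsim z^2,$$

so $F_+\gtrsim z^4+\theta\sin z\gtrsim z^4+\theta z$.

(a) By (F1), $V=4\int_0^\pi F_+^{-1/2}dz$. Substitute $z=\theta^{1/3}t$. By (A.1), $V\lesssim\theta^{-1/3}$, and by dominated convergence

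$$\theta^{1/3}V\to c_0=8\int_0^\infty(t^4+16t)^{-1/2}dt\qquad(\theta\to0).$$

The lower bound follows from this limit and from $F_+\le8$.

(b) The dual exponent of $p$ is $p'=9/5<2$. Let $w(z)=(z^4+\theta z)^{-1/2}$. By scaling,

$$\|w\|_{L^{p'}(0,\infty)}=C\theta^{-13/27}\asymp V\theta^{-4/27}.$$

By (A.1) and Hölder's inequality, this proves the bound for the partners $k_2$ and $k_3$.

For $k_1$, let $\rho(z)=(\cos\theta-\cos z)^2/(4\sin\theta\sin z)$, so that $F_-=F_+(\rho-1)/(\rho+1)$. A computation gives

$$\frac{d\log\rho}{dz}=\frac{1-\cos\theta\cos z+\sin^2z}{\sin z\,(\cos\theta-\cos z)} .$$

Since $1-\cos\theta\cos z\ge|\cos\theta-\cos z|$, this derivative has modulus at least $1/z$. Thus $\rho$ decreases from $\infty$ to $0$ on $(0,\theta)$, and increases from $0$ to $\infty$ on $(\theta,\pi)$. Let $z_-<\theta<z_+$ be the two roots of $\rho=1$. Then $\rho\ge z_-/z$ for $z<z_-$, and $\rho\ge z/z_+$ for $z>z_+$. On the two intervals where $F_->0$ we therefore have, respectively,

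$$F_-^{-1/2}\lesssim w(z)\Big(\frac{z+z_\pm}{|z-z_\pm|}\Big)^{1/2}.$$

The last factor is bounded outside $[z_\pm/2,2z_\pm]$. On that interval $w$ varies by a bounded factor, and the $p'$-th power of the last factor has bounded mean, because $p'<2$. Hence the $L^{p'}$ norm of $F_-^{-1/2}\mathbf 1(F_->0)$ is $\lesssim\|w\|_{L^{p'}(0,\infty)}$. This proves (b).

(c) Let $K_if(k)=\mathrm E_kf_i$. By (b), $f\mapsto K_if(k)$ is a bounded functional on $L^p(Vdk)$, of norm $\lesssim\omega^{-4/27}$. This bound itself belongs to $L^p(Vdk)$. By dominated convergence, $K_i$ maps weakly null sequences to norm null ones, so it is compact on $L^p(Vdk)$.

The operator $K_i$ is also a contraction on $L^1(Vdk)$, because all the marginals of $\mu$ agree. By Krasnosel'skii's interpolation theorem [7], an operator that is bounded on $L^1$ and compact on $L^p$ is compact on $L^m$ for $1<m<p$. Thus $K$ and $B$ are compact on $L^2(Vdk)$.

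Finally, by the symmetry of $\mu$, the operator $B$ is self-adjoint and

$$\int(\Delta f)^2d\mu=4\int f\,(1-B)f\,Vdk .$$

So $1-B\ge0$, and its kernel is $\mathrm{span}\{1,\omega\}$ by (F2). As $B$ is compact, $1-B$ is bounded below on the orthogonal complement of this kernel. ∎

**Remark.** The passage from an $L^2$ bound to a pointwise one along characteristics, used in Sections 7 and 9, is in the spirit of Guo's $L^2$–$L^\infty$ method for gases [6].
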